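# The derived McKay correspondence for cones, up to a cyclic group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a Gorenstein affine cone of any dimension, nonsingular outside its vertex, whose volume form has degree $d$. We prove that all projective crepant resolutions of $X$ have the same $\mathbb C^\times$-equivariant derived category. They become derived equivalent after dividing by $\mu_d$, and also after twisting into fibre bundles over $\mathbb P^{d-1}$. If the vertex is a point, positively graded noncommutative resolutions are included. For $d=1$ this proves the Bondal–Orlov conjecture for $X$. In dimension 4 the singularities outside the vertex may be arbitrary. For $d>1$ we do not know how to remove the cyclic group.

**Contents**

1. Statement of the results
2. Proofs
3. Examples
4. Discussion

References

## 1. Statement of the results

Let $X$ be a normal complex Gorenstein variety. By a *crepant resolution* we mean a projective birational morphism $f\colon Y\to X$ with $Y$ nonsingular and $K_Y=f^*K_X$. If $X=\operatorname{Spec}R$, a *noncommutative crepant resolution* is an algebra $\Lambda=\operatorname{End}_R(M)$, with $M\neq0$ finitely generated and reflexive, that is Cohen–Macaulay over $R$ and has finite global dimension. We write $D(Y)$ for the bounded derived category of coherent sheaves, and $D_H(Y)$ for its $H$-equivariant version.

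For $X=\mathbb C^n/G$ with $G\subset\mathrm{SL}(n,\mathbb C)$ finite, [Ito–Reid] matched the exceptional divisors of $Y$ with the junior conjugacy classes of $G$. All the Betti numbers of $Y$ were later computed in [Batyrev] and [Denef–Loeser]. The expected explanation is the following; see [Reid], [Bondal–Orlov] and [Van den Bergh].

**Conjecture 1.1.** *All crepant resolutions of $X$, commutative or not, are derived equivalent. In particular, $D(Y)\simeq D_G(\mathbb C^n)$ if $X=\mathbb C^n/G$.*

This is known in dimension 3 ([BKR], [Bridgeland], [Van den Bergh]). In higher dimension, the known cases rest on extra structure that describes the resolutions: toric geometry [Kawamata], a symplectic form [Bezrukavnikov–Kaledin], or a given presentation by variation of GIT ([Halpern-Leistner], [BFK]). We assume only a grading on $X$, and need no description of $Y$.

**Definition 1.2.** A *cone of index* $d\ge1$ is $X=\operatorname{Spec}R$, where $R=\bigoplus_{k\ge0}R_k$ is a finitely generated normal Gorenstein domain and $\omega_R$ is free on a generator of degree $d$. Its *vertex* is $X^0=\operatorname{Spec}R_0$, which may have positive dimension. We set $X^*=X\setminus X^0$.

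The action of $\mathbb C^\times$ lifts to every crepant resolution $Y$ (see 2.1). Let $b=(b_1,\dots,b_m)$ be positive integers with sum $d$, and let $N=\mathbb C^m$ have coordinates $z_i$ of degree $-b_i$. The *twist* of $Y$ is
$$Y_b=[\,(Y\times(N\setminus0))/\mathbb C^\times\,].$$
For $b=(d)$ this is the orbifold $[Y/\mu_d]$. For $b=(1,\dots,1)$ it is a nonsingular variety with trivial canonical class, a Zariski locally trivial bundle over $\mathbb P^{d-1}$ with fibre $Y$.

The index generalises the age of [Ito–Reid]. If the scalars in $G$ form the group $\mu_r$, then $\mathbb C^n/G$, graded by degree divided by $r$, has index $n/r$. This is the age of $\frac1r(1,\dots,1)$.

**Theorem 1.3 (removing the vertex).** *Let $f\colon Y\to X$ be a crepant resolution of a cone of index $d$, and $Y^*=f^{-1}(X^*)$. Then*
$$D(Y_b)\simeq D_{\mathbb C^\times}(Y^*\times N).$$
*If $K$ is the total space of the canonical bundle of the orbifold $[Y^*/\mathbb C^\times]$, with $\mathbb C^\times$ scaling its fibres, then*
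$$D([Y/\mu_d])\simeq D(K)\qquad\text{and}\qquad D_{\mathbb C^\times}(Y)\simeq D_{\mathbb C^\times}(K).$$

The part of $Y$ lying over the vertex does not appear on the right-hand sides. This leads to our main result. Call a noncommutative crepant resolution *positive* if $M$ is graded and $\Lambda_{<0}=0$.

**Theorem 1.4.** *Let $X$ be a cone of index $d$. Suppose that $X^*$ is nonsingular, or that $\dim X\le4$. Then each of the categories*
$$\text{(i) } D_{\mathbb C^\times}(Y),\qquad\text{(ii) } D([Y/\mu_d]),\qquad\text{(iii) } D(Y_b)$$
*is independent of the crepant resolution $Y$, up to equivalence.*

*If $X^*$ is nonsingular and $R_0=\mathbb C$, every positive noncommutative crepant resolution $\Lambda$ gives the same three categories. Here (i) means the bounded derived category of finitely generated $\mathbb Z$-graded $\Lambda$-modules, (ii) that of $\mathbb Z/d$-graded $\Lambda$-modules, and (iii) that of equivariant coherent $\Lambda[z]$-modules on $X\times(N\setminus0)$.*

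**Corollary 1.5.** *Let $X$ be a cone of index $1$, with $X^*$ nonsingular or $\dim X\le4$. Then all crepant resolutions of $X$ are derived equivalent. If $X^*$ is nonsingular and $R_0=\mathbb C$, they are also derived equivalent to every positive noncommutative crepant resolution.*

Quotient singularities often carry several gradings, and these can be used one after another. Let $G\subset\mathrm{SL}(V)$ be finite, $n=\dim V$, and let
$$V=V_0\oplus V_1\oplus\dots\oplus V_k$$
be a $G$-invariant decomposition with $V_i\ne0$ for $i\ge1$. For $i\ge1$, write $T_i\cong\mathbb C^\times$ for the group scaling $V_i$, and put $C_i=G\cap T_i$ and $d_i=\dim V_i/|C_i|$. The torus $T=\prod T_i/C_i$ acts on $V/G$. The group $\Gamma=(G\times\prod T_i)/\prod C_i$ acts on $V$, and is an extension of $T$ by $G$. Let $G'\subset\Gamma$ be the inverse image of $A=\prod\mu_{d_i}\subset T$.

**Theorem 1.6.** *Suppose that $k\ge n-3$. Then every crepant resolution $Y$ of $V/G$ satisfies*
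$$D_T(Y)\simeq D_\Gamma(V)\qquad\text{and}\qquad D_A(Y)\simeq D_{G'}(V).$$
*If all $d_i=1$, then $D(Y)\simeq D_G(V)$.*

The hypothesis can be met for every subgroup of $\mathrm{SL}(n,\mathbb C)$ contained in $\mathrm{GL}(4)\times\mathrm{GL}(1)^{n-4}$.

**1.7. Scope and sources.** These results fall short of Conjecture 1.1. We obtain the conjecture itself only in index 1, and we do not treat all finite subgroups of $\mathrm{SL}(n,\mathbb C)$ for $n\ge5$. What is missing is discussed in §4.

Our main tool is the window theorem of [Halpern-Leistner] and [BFK], which grew out of work of Kawamata, Van den Bergh, Herbst–Hori–Page and Segal. For $Y=\mathbb C^n$, adding a coordinate of degree $-n$ is the familiar proof of the McKay correspondence for $\frac1n(1,\dots,1)$. Our contribution is to apply this device to an unknown resolution $Y$. The calculation in 2.5 is close to that of [Minamoto–Mori]. The comparison of two *noncommutative* resolutions in (i) and (ii) is essentially contained in their work and in [Hanihara].

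## 2. Proofs

Throughout, a function or form $\varphi$ has degree $k$ if $t^*\varphi=t^k\varphi$ for $t\in\mathbb C^\times$.

### 2.1. Lifting torus actions

**Lemma.** *An action of a torus $H$ on $X$ lifts to every crepant resolution $f\colon Y\to X$.*

*Proof.* Let $\pi\colon W\to X$ be an $H$-equivariant resolution. Since $X$ has canonical singularities and $W$ is nonsingular, a divisorial valuation that does not appear on $W$ has positive discrepancy over $X$. Hence every prime divisor of $Y$ appears on $W$.

Remove from $W$ the exceptional divisors that do not appear on $Y$. The result $W'$ is $H$-invariant, since $H$ is connected, and it is isomorphic to $Y$ in codimension 1. An $f$-ample line bundle $L$ therefore defines a line bundle $L'$ on $W'$. This can be linearised, because $H$ is a torus and $W'$ is normal. Thus $H$ acts on $\bigoplus f_*L^k=\bigoplus(\pi|_{W'})_*L'^k$, whose relative Proj is $Y$. Q.E.D.

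### 2.2. Crossing one wall

We use the following case of [Halpern-Leistner], Theorem 2.10 and §4.1; see also [BFK], Theorem 3.5.2.

**Window theorem.** *Let a reductive group $H$ act on a nonsingular quasiprojective variety $Z$, and let $\lambda\colon\mathbb C^\times\to H$ be central, with fixed locus $F$. Let $S^+$ and $S^-$ be the sets of points having a limit under $\lambda(t)$ as $t\to0$ and $t\to\infty$ respectively. Suppose that $S^\pm$ are closed, that the limit maps $S^\pm\to F$ are morphisms, and that $\lambda$ has weight $0$ on $\omega_Z|_F$. Then*
$$D_H(Z\setminus S^+)\simeq D_H(Z\setminus S^-).$$

More precisely, let $\eta$ be the sum of the positive weights on the normal bundle of a component of $F$. The complexes on $Z$ whose derived restriction to each component has weights in $[0,\eta)$ form a subcategory, and this subcategory restricts by an equivalence to either side.

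### 2.3. Crossing all the walls

The key observation is that the weights of $\mathbb C^\times$ add up to the *same* number $d$ at every fixed point of $Y$, because the volume form vanishes nowhere. Multiplying by $N$ therefore makes every wall crepant at once.

**Proposition.** *Let a reductive group $H$ act on a nonsingular quasiprojective variety $Y$, and let $\lambda\colon\mathbb C^\times\to H$ be central. Assume that*

1. *every point of $Y$ has a limit as $t\to0$;*
2. *the set $Y^\infty$ of points having a limit as $t\to\infty$ is closed;*
3. *$Y$ has a nowhere vanishing volume form $\Omega$ of $\lambda$-degree $d$.*

*Let $N$ be a representation of $H$ whose coordinates have negative $\lambda$-degrees with sum $-d$. Then*
$$D_H\bigl(Y\times(N\setminus0)\bigr)\simeq D_H\bigl((Y\setminus Y^\infty)\times N\bigr).$$

*Proof. Step 1. Ordering the fixed points.* Choose an $H$-equivariant locally closed embedding $Y\subset\mathbb P(E)$, and let $E=\bigoplus E_c$ be the decomposition into $\lambda$-weight spaces. Each $E_c$ is $H$-invariant. For $y=[e]$, let $\alpha(y)\le\beta(y)$ be the least and the greatest $c$ with $e_c\ne0$. The limits of $y$ in $\mathbb P(E)$ as $t\to0$ and $t\to\infty$ are $[e_{\alpha(y)}]$ and $[e_{\beta(y)}]$. The sets $\{\alpha\ge c\}$ and $\{\beta\le c\}$ are linear sections of $Y$, hence closed.

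*Step 2. The strata.* Put $Z=Y\times N$. As $t\to\infty$ every point of $N$ tends to $0$, whereas only $0$ has a limit as $t\to0$. The fixed locus of $Z$ is therefore the disjoint union of the sets $F_c=\{\alpha=\beta=c\}\times0$. The points that tend to $F_c$ as $t\to0$ and as $t\to\infty$ form the sets
$$S_c^+=\{y\in Y\mid\alpha(y)=c\}\times0,\qquad S_c^-=\{y\in Y^\infty\mid\beta(y)=c\}\times N.$$
On each of these the limit map is projection to $\mathbb P(E_c)$, so is a morphism. By Step 1 and (2), the unions $\bigcup_{a\ge c}S_a^+$ and $\bigcup_{a\le c}S_a^-$ are closed.

*Step 3. The walls.* Consider the $H$-invariant open set
$$Z_c=Z\setminus\Bigl(\bigcup_{a<c}S_a^-\ \cup\ \bigcup_{a>c}S_a^+\Bigr).$$
Its fixed locus is $F_c$. Since $\alpha\le\beta$, it contains $S_c^+$ and $S_c^-$, and these are closed in $Z_c$ by Step 2. The form $\Omega\wedge dz_1\wedge\dots\wedge dz_m$ is a generator of $\omega_Z$ of degree $0$. Hence 2.2 gives
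$$D_H(Z_c\setminus S_c^+)\simeq D_H(Z_c\setminus S_c^-).$$

*Step 4. Conclusion.* By definition $Z_c\setminus S_c^-=Z_{c+1}\setminus S_{c+1}^+$, so these equivalences can be composed. For $c\ll0$, assumption (1) gives $Z_c\setminus S_c^+=Y\times(N\setminus0)$. For $c\gg0$ we have $Z_c\setminus S_c^-=(Y\setminus Y^\infty)\times N$. Q.E.D.

### 2.4. Proof of Theorem 1.3

Every point of $X$ has a limit as $t\to0$, and the points with a limit as $t\to\infty$ are those of $X^0$. Since $f$ is proper, $Y$ satisfies (1) and (2), with $Y^\infty=f^{-1}(X^0)$. Since $f$ is crepant, the generator of $\omega_R$ pulls back to a form satisfying (3). The proposition with $H=\mathbb C^\times$ gives the first statement.

Now take $b=(d)$. The canonical bundle of $[Y^*/\mathbb C^\times]$ is $\mathcal O(-d)$, so that $K=[(Y^*\times N)/\mathbb C^\times]$. This gives the second statement.

For the third, take $H=\mathbb C^\times\times\mathbb C^\times$, with the second factor scaling $N=\mathbb C$. That factor acts simply transitively on $N\setminus0$, and so $[(Y\times(N\setminus0))/H]=[Y/\mathbb C^\times]$. Q.E.D.

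### 2.5. The noncommutative case

Assume that $R_0=\mathbb C$. Write $\mathfrak m=R_{>0}$ and $n=\dim X$, and let $\Lambda$ be a positive noncommutative crepant resolution. View $B=\Lambda[z_1,\dots,z_m]$ as a sheaf of algebras on $X\times N$, and put
$$U_-=X\times(N\setminus0),\qquad U_+=X^*\times N.$$
Let $\mathcal D_\pm$ be the bounded derived category of $\mathbb C^\times$-equivariant coherent $B$-modules on $U_\pm$.

**Lemma.** *$\mathcal D_-\simeq\mathcal D_+$. The same holds equivariantly for a second $\mathbb C^\times$ scaling $N$.*

*Proof.* Let $\mathcal W\subset D^b(\operatorname{gr}B)$ be the thick subcategory generated by $B,B(1),\dots,B(d-1)$. We show that both restriction functors $\mathcal W\to\mathcal D_\pm$ are equivalences.

*Step 1. Duality.* The trace form gives a map of graded bimodules $\Lambda\to\operatorname{Hom}_R(\Lambda,R)$. It is an isomorphism in codimension 1, and hence everywhere, since both sides are reflexive. As $\Lambda$ is Cohen–Macaulay, $\Lambda\cong R\operatorname{Hom}_R(\Lambda,R)$. By local duality, the only local cohomology of $\Lambda$ at $\mathfrak m$ is $H^n_{\mathfrak m}(\Lambda)$, which is the graded dual of $\Lambda(-d)$. It lives in degrees $\le-d$.

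*Step 2. Full faithfulness.* The local cohomology of $B$ along the complement of $U_+$ is $H^n_{\mathfrak m}(\Lambda)\otimes\mathbb C[z]$, in degrees $\le-d$. Along the complement of $U_-$ it is $\Lambda\otimes H^m_{(z)}(\mathbb C[z])$, in degrees $\ge\sum b_i=d$. Thus $B_k\to R\Gamma(U_\pm,B)_k$ is an isomorphism for $|k|<d$. Both functors are therefore fully faithful on the generators of $\mathcal W$, and so on $\mathcal W$.

Since $\mathcal W$ is idempotent complete, its images are thick. Since $B$ has finite global dimension, the $B(k)$ with $k\in\mathbb Z$ generate $\mathcal D_\pm$. It remains to obtain every $B(k)$ from $d$ consecutive ones.

*Step 3. Generation on $U_-$.* The Koszul complex of $z_1,\dots,z_m$ is exact on $U_-$. Its end terms are $B(d)$ and $B$, and its other terms are sums of $B(k)$ with $0<k<d$. Twisting it gives every $B(k)$, by induction upwards and downwards.

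*Step 4. Generation on $U_+$.* Let $P_\bullet$ be the minimal graded projective resolution of $\Lambda_0=\Lambda/\Lambda_{>0}$. It is finite, $P_0=\Lambda$, and the other $P_i$ are generated in degrees $\ge1$. By Step 1,
$$R\operatorname{Hom}_\Lambda(\Lambda_0,\Lambda)=R\operatorname{Hom}_R(\Lambda_0,R)=\operatorname{Hom}_{\mathbb C}(\Lambda_0,\mathbb C)(d)[-n].$$
Hence the minimal complex $\operatorname{Hom}_\Lambda(P_\bullet,\Lambda)$ resolves a module concentrated in degree $-d$, and its terms are generated in degrees $\ge-d$. It follows that $P_i$ is generated in degrees $1,\dots,d$ for $i\ge1$.

The module $\Lambda_0$ is supported at the vertex, so $P_\bullet$ is exact on $X^*$. Thus on $X^*$ the module $\Lambda$ lies in the thick subcategory generated by $\Lambda(-1),\dots,\Lambda(-d)$. Dualising the resolution of $\Lambda_0$ as a module on the other side, we see that $\Lambda$ also lies in the one generated by $\Lambda(1),\dots,\Lambda(d)$. Tensor with $\mathbb C[z]$ and conclude by induction as in Step 3.

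All these complexes are homogeneous for the degree in $z$. For the last assertion, use the same argument with arbitrary shifts allowed in that second grading. Q.E.D.

### 2.6. Threefold slices

The next lemma handles singularities outside the vertex.

**Lemma.** *Let a torus $H$ act with finite stabilisers on a normal quasiprojective Gorenstein variety $U$, with $\dim U-\dim H\le3$. Let $Y$ and $Y'$ be crepant resolutions of $U$. Then $D_{H'}(Y\times N)\simeq D_{H'}(Y'\times N)$ for every homomorphism of tori $H'\to H$ and every representation $N$ of $H'$.*

*Proof.* By [BCHM], Corollary 1.1.3, the map $Y\dashrightarrow Y'$ is a composite of flops $Y_i\to X_i\leftarrow Y_{i+1}$ over $U$. We may assume by induction that $Y_i$ is nonsingular. Then $H$ acts on $Y_i$ by 2.1. It also acts on $X_i$ and $Y_{i+1}$, which are relative Proj of section algebras of linearised line bundles on $Y_i$.

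By Sumihiro's theorem and Luna's slice theorem, $U$ is covered by equivariant étale maps $H\times S\to U$ with $\dim S\le3$. The flop pulls back to the product of $H$ with a flop of a nonsingular variety of dimension $\le3$. Such a flop is again nonsingular [Kollár], and the structure sheaf of the fibre product is the kernel of a derived equivalence ([Bridgeland], [Chen]). Both statements are local in the étale topology of the base. Hence $Y_{i+1}$ is nonsingular, and $\mathcal O_{Y_i\times_{X_i}Y_{i+1}}$ defines an equivalence $D(Y_i)\simeq D(Y_{i+1})$. The same holds after multiplying by $N$.

This kernel is equivariant. The functor, its adjoint, and the unit and counit are therefore defined on the $H'$-equivariant categories. The unit and counit are isomorphisms there, because this can be checked after forgetting the action. Q.E.D.

### 2.7. Proof of Theorem 1.4 and Corollary 1.5

By 2.4, each of the three categories has the form $D_{H'}(Y^*\times N)$, where $H'$ is $\mathbb C^\times$ or $(\mathbb C^\times)^2$.

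If $X^*$ is nonsingular, then $Y^*=X^*$, because a crepant resolution of a nonsingular variety is an isomorphism. If $\dim X\le4$, apply 2.6 to $U=X^*$, on which $\mathbb C^\times$ has finite stabilisers. In either case the category does not depend on $Y$.

Now let $X^*$ be nonsingular and $R_0=\mathbb C$. For $b=(d)$, graded modules over $\Lambda[z^{\pm1}]$ are the same as $\mathbb Z/d$-graded $\Lambda$-modules. With the second grading added, they are the same as $\mathbb Z$-graded $\Lambda$-modules. Thus the three categories attached to $\Lambda$ are the categories $\mathcal D_-$ of 2.5.

On $X^*$ the Cohen–Macaulay module $\operatorname{End}M$ is locally free. A reflexive module over a regular ring with projective endomorphism ring is itself projective ([Auslander–Goldman], Theorem 4.4), so $M$ is locally free on $X^*$. Morita equivalence now gives $\mathcal D_+\simeq D_{H'}(X^*\times N)$, and 2.5 completes the proof of the theorem.

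The corollary is (ii) with $d=1$. Q.E.D.

### 2.8. Proof of Theorem 1.6

Let $N_i=\mathbb C$ have a coordinate of degree $-d_i$ for $T_i/C_i$, that is, of degree $-\dim V_i$ for $T_i$. The other factors of $T$ act trivially on $N_i$. Put $N=\prod N_i$ and $N_i^*=N_i\setminus0$. Let $V^{(i)}\subset V$ be the open set where $v_1,\dots,v_i$ are all nonzero, and let $Y^{(i)}\subset Y$ be the inverse image of $V^{(i)}/G$.

*Step 1. Removing the loci $v_i=0$.* Apply Proposition 2.3 with $\lambda=T_i/C_i$ and the representation $N_i$ to the variety
$$Y^{(i-1)}\times N_1\times\dots\times N_{i-1}\times N_{i+1}^*\times\dots\times N_k^*.$$
Limits as $t\to0$ exist in $V^{(i-1)}/G$, and hence in $Y^{(i-1)}$ by properness. Limits as $t\to\infty$ exist exactly over $v_i=0$. The volume form has degree $d_i$. Taking $i=1,\dots,k$ in turn gives
$$D_A(Y)=D_T\bigl(Y\times\textstyle\prod N_i^*\bigr)\simeq D_T(Y^{(k)}\times N).$$
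The same argument applies to $\Gamma$ acting on $V$, with $\lambda=T_i$, and gives
$$D_{G'}(V)=D_\Gamma\bigl(V\times\textstyle\prod N_i^*\bigr)\simeq D_\Gamma(V^{(k)}\times N).$$

*Step 2. Comparing what remains.* The torus $T$ has dimension $k\ge n-3$, and acts on $U=V^{(k)}/G$ with finite stabilisers. Let $Y'$ be the component of the $G$-Hilbert scheme of $V^{(k)}$ that contains the free orbits. The exceptional locus of $Y'\to U$ is $T$-invariant of dimension $\le n-1$, so the fibres have dimension $\le n-1-k\le2$. Hence $\dim Y'\times_UY'\le n+1$.

Under this inequality, [BKR], Theorem 1.1 says that $Y'$ is a crepant resolution of $U$, and that the universal cluster defines an equivalence $D(Y')\simeq D_G(V^{(k)})$. The universal cluster is $\Gamma$-invariant. As at the end of 2.6, we therefore get
$$D_T(Y'\times N)\simeq D_\Gamma(V^{(k)}\times N).$$
Finally, Lemma 2.6 gives $D_T(Y'\times N)\simeq D_T(Y^{(k)}\times N)$.

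This proves that $D_A(Y)\simeq D_{G'}(V)$. If all $d_i=1$, then $A=1$ and $G'=G$. To obtain $D_T(Y)\simeq D_\Gamma(V)$, repeat both steps with $T$ and $\Gamma$ multiplied by the torus $(\mathbb C^\times)^k$ that scales $N$. Q.E.D.

## 3. Examples

**Example 1 (anticanonical cones).** Let $W$ be nonsingular and projective over an affine variety, with $-K_W$ ample. Then
$$X=\operatorname{Spec}\bigoplus_{k\ge0}H^0(W,-kK_W)$$
is a cone of index 1 with $X^*$ nonsingular. One crepant resolution is the total space of $K_W$. By Corollary 1.5, every other one is derived equivalent to it. We need no knowledge of the flops that join them, nor of whether the intermediate models are nonsingular.

**Example 2 (a second grading).** Let $P$ be any Fano manifold with $-K_P=dL$, and let $X$ be the cone over $P\times\mathbb P^{d-1}$ for the polarisation $L\boxtimes\mathcal O(1)$. With its usual grading, $X$ has index $d$.

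Grade it instead by the degree in one homogeneous coordinate $z_1$ of $\mathbb P^{d-1}$. The complement of the new vertex is the product of the punctured cone over $P$ with $\mathbb C^{d-1}$. It is nonsingular, and the coordinates $z_j/z_1$ have degree $-1$. The new index is thus $d-(d-1)=1$, and all crepant resolutions of $X$ are derived equivalent. For $P=\mathbb P^{d-1}$ this recovers the standard flop.

**Example 3 (simple flops).** Suppose that $P=\mathbb P(E)=\mathbb P(E')$ for ample bundles $E,E'$ of rank $r\ge2$ on two projective manifolds. Suppose also that the two tautological classes agree, and that $-K_P$ is $r$ times this class. The cone over $P$ has index $r$, and the total spaces $Y$ and $Y'$ of the dual bundles are crepant resolutions of it.

Each has a single fixed component, so 2.3 crosses only one wall. Theorem 1.3 then reduces to the McKay correspondence for $\frac1r(1,\dots,1)$ along the zero section. It identifies both $D([Y/\mu_r])$ and $D([Y'/\mu_r])$ with the derived category of the total space of $K_P$.

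**Example 4 (the Igusa quartic).** Let $G\subset\mathrm{SL}(4,\mathbb C)$ be the group of order 64 generated by the scalar $i$ and the tensor products of pairs of Pauli matrices. Besides the 4 scalars, it has 15 conjugacy classes with eigenvalues $(1,1,-1,-1)$ and 15 with eigenvalues $(i,i,-i,-i)$. The numbers of classes of age $0,1,2,3$ are therefore
$$1,\ 16,\ 16,\ 1.$$
The quotient $\mathbb C^4/G$ is the cone over the Igusa quartic. It is resolved by the total space of the canonical bundle of $\overline M_{0,6}$, which has these Betti numbers.

Since $i$ is junior, the index is 1. Theorem 1.6 gives $D(Y)\simeq D_G(\mathbb C^4)$ for this resolution and for every other crepant resolution. The group is neither abelian nor symplectic. Moreover, every $Y$ has a compact exceptional divisor, so the inequality $\dim Y\times_XY\le5$ required by [BKR] fails.

## 4. Discussion

**4.1. Removing the cyclic group.** The group $\mathbb Z/d$ acts on $D([Y/\mu_d])$ by tensoring with characters of $\mu_d$, and $D(Y)$ is recovered as the category of equivariant objects. Theorem 1.4 thus attaches one category to $X$, and each crepant resolution gives an action of $\mathbb Z/d$ on it. Two resolutions are derived equivalent if their actions are conjugate. Our equivalences do not show this, because tensoring with a character shifts every window in 2.2 by one step. On the noncommutative side, compare the roots of the inverse dualising bimodule studied in [Hanihara].

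**4.2. Higher dimensional quotients.** Theorem 1.3 and Step 1 of 2.8 hold for every finite $G\subset\mathrm{SL}(n,\mathbb C)$. The condition $k\ge n-3$ is used only over the complement of the vertex, where the stabilisers are smaller. An induction on the dimension would need the untwisted correspondence for those stabilisers, in a form that glues. The graded statement does not supply this.

**4.3. Projectivity.** We used an ample line bundle to order the fixed components in 2.3. On a nonprojective resolution, closures of $\mathbb C^\times$-orbits can form cycles, and our argument then gives no information.

**4.4. Neighbouring conjectures.** Some stronger forms of Conjecture 1.1 have recently been disproved. An inequality of canonical divisors need not give an embedding of derived categories [Zhang–Zhang], and strongly crepant *categorical* resolutions need not be unique [MCR]. It is natural to ask whether the group $\mu_d$ in Theorem 1.4 is sometimes really needed for noncommutative resolutions.

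## References

[Auslander–Goldman] M. Auslander and O. Goldman, Maximal orders, Trans. Amer. Math. Soc. **97** (1960), 1–24

[BFK] M. Ballard, D. Favero and L. Katzarkov, Variation of geometric invariant theory quotients and derived categories, J. reine angew. Math. **746** (2019), 235–303

[Batyrev] V. Batyrev, Non-Archimedean integrals and stringy Euler numbers of log-terminal pairs, J. Eur. Math. Soc. **1** (1999), 5–33

[Bezrukavnikov–Kaledin] R. Bezrukavnikov and D. Kaledin, McKay equivalence for symplectic resolutions of quotient singularities, Proc. Steklov Inst. Math. **246** (2004), 13–33

[BCHM] C. Birkar, P. Cascini, C. Hacon and J. McKernan, Existence of minimal models for varieties of log general type, J. Amer. Math. Soc. **23** (2010), 405–468

[Bondal–Orlov] A. Bondal and D. Orlov, Derived categories of coherent sheaves, Proc. ICM (Beijing, 2002), Vol. II, 47–56

[Bridgeland] T. Bridgeland, Flops and derived categories, Invent. Math. **147** (2002), 613–632

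[BKR] T. Bridgeland, A. King and M. Reid, The McKay correspondence as an equivalence of derived categories, J. Amer. Math. Soc. **14** (2001), 535–554

[Chen] J.-C. Chen, Flops and equivalences of derived categories for threefolds with only terminal Gorenstein singularities, J. Differential Geom. **61** (2002), 227–261

[Denef–Loeser] J. Denef and F. Loeser, Motivic integration, quotient singularities and the McKay correspondence, Compositio Math. **131** (2002), 267–290

[Halpern-Leistner] D. Halpern-Leistner, The derived category of a GIT quotient, J. Amer. Math. Soc. **28** (2015), 871–912

[Hanihara] N. Hanihara, Calabi–Yau completions for roots of dualizing dg bimodules, arXiv:2412.18753

[Ito–Reid] Y. Ito and M. Reid, The McKay correspondence for finite subgroups of SL(3,C), in Higher-dimensional complex varieties (Trento, 1994), de Gruyter, 1996, 221–240

[Kawamata] Y. Kawamata, Log crepant birational maps and derived categories, J. Math. Sci. Univ. Tokyo **12** (2005), 211–231

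[Kollár] J. Kollár, Flops, Nagoya Math. J. **113** (1989), 15–36

[MCR] Minimal categorical resolutions need not exist, arXiv:2612.34707

[Minamoto–Mori] H. Minamoto and I. Mori, The structure of AS-Gorenstein algebras, Adv. Math. **226** (2011), 4061–4095

[Reid] M. Reid, La correspondance de McKay, Séminaire Bourbaki, Astérisque **276** (2002), 53–72

[Van den Bergh] M. Van den Bergh, Non-commutative crepant resolutions, in The legacy of Niels Henrik Abel, Springer, 2004, 749–770

[Zhang–Zhang] N. Zhang and S. Zhang, Counterexamples to the inequality part of the DK conjecture in every dimension at least three, arXiv:2612.01502
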